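\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}
\title{\bf Closed convex sets in $\C^n$ with Oka complement and the equation $\phi=\bar\psi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

Starting from the equation $\phi=\bar\psi$ in the theory of stationary surfaces in $\R^4_1$, we classify the closed convex sets in $\C^n$ whose complement is an Oka manifold. The only exceptions are the products of $\C^{n-1}$ with a convex plane set having more than one point. In particular $\C^2\setminus\R^2$ is Oka. For non-convex sets we give a criterion in terms of exponential sums, which covers all holomorphically convex compact subsets of $(\C^*)^n$, $n\ge2$. As an application, pairs of holomorphic functions with $\phi\ne\bar\psi$ are shown to satisfy a Runge theorem.

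\hspace{2mm}

{\bf Keywords:} Oka manifold, convex set, totally real plane, shear, stationary surface\\

{\bf MSC(2020):\hspace{2mm} 32Q56, 32E30, 32M17, 53A10}

\section{Introduction}

In \cite{MW} Ma and Wang classified the complete algebraic stationary surfaces in $\R^4_1$ with total curvature $4\pi$. A stationary surface has two Gauss maps $\phi,\psi$, and it is immersed only as long as the equation
\begin{equation}\label{eq-main}
\phi=\bar\psi
\end{equation}
has no solution. Their device for this equation is to look first at the locus where two moduli agree. They used it to produce solutions, whereas here we want to avoid them. For finite values, \eqref{eq-main} is equivalent to a pair of equal-modulus conditions:
\begin{equation}\label{eq-moduli}
|\e^{\phi}|=|\e^{\psi}|,\qquad |\e^{\ii\phi}|=|\e^{-\ii\psi}|.
\end{equation}
So an exponential map sends the forbidden set, which is an unbounded totally real plane in $\C^2$, onto a compact torus. We apply this observation to a problem in Oka theory.

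Recall that a complex manifold $Y$ is \emph{Oka} if holomorphic maps from compact convex sets in $\C^m$ to $Y$ can be approximated by entire maps $\C^m\to Y$. Kusakabe \cite{Ku2} proved that the complement of a polynomially convex compact set in $\C^n$, $n\ge2$, is Oka. More generally, he proved this for holomorphically convex compact sets in Stein manifolds with the density property. He also showed that $\C^n\setminus\R^k$ is Oka for $n\ge2$, leaving aside the pairs
\[
(n,k)=(2,1),\ (2,2),\ (3,3).
\]
Forstneri\v{c} and Wold \cite{FW} treated closed convex sets which contain no real line. They also treated convex sets with $C^1$ boundary which meet no complex tangent hyperplane in a set containing a half-line. (See \cite{Fo3} for a survey.) Neither hypothesis holds for $\R^2\subset\C^2$ or for the tubes around it. Our main result decides the question for every convex set.

\bigskip\noindent
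{\bf Theorem A}~~ Let $E\ne\C^n$ be a closed convex subset of $\C^n$. Then $\C^n\setminus E$ is an Oka manifold, unless $E=\lambda^{-1}(E_0)$ for a non-zero complex linear form $\lambda$ and a convex set $E_0\subset\C$ with more than one point. In the latter case it is not Oka. In particular, $\C^2\setminus\R^2$ is Oka.

\bigskip
To our knowledge this is new already for $E=\R^2$, although we do not claim that every special case is new. For instance, $\C^2\setminus\R$ covers the complement of a circle in $\C^*\times\C$, to which Kusakabe's theorem applies. For $\R^2$ the same covering leads to $(\C^*)^2$, where as far as we know the density property is not available.

This points to the technical difficulty. The proofs in \cite{Ku2,FW} rest on families of attracting basins, so they need automorphisms which contract volume. The automorphisms that we can control on the whole of an unbounded set $E$ are composed of the shears
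\begin{equation}\label{eq-shear}
z\mapsto z+c\,\e^{\mu(z)}v,\qquad \mu(v)=0,
\end{equation}
where $\mu$ is a linear form whose real part is bounded above on $E$. These preserve volume. We therefore use no basins. We transport a thickened coordinate cross instead, and this turns out to be enough.

The method is not restricted to convex sets. Let $B(E)$ denote the set of complex linear forms $\mu$ with $\sup_E\re\mu<\infty$. We call a closed set $E$ \emph{exponentially convex} if for every $a\notin E$ there is a finite sum $H=\sum c_\alpha\e^{\mu_\alpha}$, with $c_\alpha\in\C$ and $\mu_\alpha\in B(E)$, such that $|H(a)|>\sup_E|H|$. Theorem~A is deduced from the following result.

\bigskip\noindent
{\bf Theorem B}~~ Let $E\subset\C^n$ be a non-empty exponentially convex set. If $B(E)$ contains two forms which are linearly independent over $\C$, then $\C^n\setminus E$ is an Oka manifold.

\bigskip
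Two ideas in the proof come from earlier work. Approximating flows by compositions of shears is the method of Anders\'en \cite{An}, Anders\'en--Lempert \cite{AL} and Forstneri\v{c}--Rosay \cite{FR}. Varolin \cite{Va} developed its volume-preserving form on $(\C^*)^n$. The connectedness argument in Section~4.2, with a transition across a thin slab, follows Kusakabe \cite{Ku1}. We prove the versions that we need.

The paper is arranged as follows. Section~2 collects the basic facts. Section~3 derives Theorem~A from Theorem~B, and Section~4 proves Theorem~B. In Section~5 we give non-convex examples and return to equation \eqref{eq-main}. Two technical lemmas are proved in Appendices~A and~B.

\section{Preliminary}

We use the norm $|z|=\max_j|z_j|$ and the standard basis $e_1,\dots,e_n$ of $\C^n$. For a compact set $K\subset\C^m$, we write $\cO(K,Y)$ for the holomorphic maps from an unspecified neighborhood of $K$ to $Y$, and $\cO(K)=\cO(K,\C)$. When $Y\subset\C^n$, this space carries the topology of uniform convergence on $K$.

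\begin{definition}\cite{Fo1,Fo2}
A complex manifold $Y$ is \emph{Oka} if, for every $m$ and every compact convex set $K\subset\C^m$, each $f\in\cO(K,Y)$ is a uniform limit on $K$ of holomorphic maps $\C^m\to Y$.
\end{definition}

The next theorem explains the interest of this notion. It is used only in Section~5.

\begin{theorem}\label{thm-oka}\cite{Fo1,Fo2}
Let $Y$ be an Oka manifold, $S$ a Stein manifold, and $K\subset S$ a compact $\cO(S)$-convex set. Any continuous map $S\to Y$ which is holomorphic near $K$ can be approximated uniformly on $K$ by holomorphic maps $S\to Y$.
\end{theorem}

\begin{remark}\label{rem-product}
If $Y$ is Oka, so is $Y\times\C^l$, since the last components can be approximated by polynomials. If an Oka manifold is an unbranched holomorphic covering of $Y'$, then $Y'$ is Oka, since maps from convex sets can be lifted.
\end{remark}

We need two consequences of Cartan's Theorem~B on convex domains \cite{Ho}.

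\begin{lemma}\label{lem-cartan}
(1) Let $L\subset\C^N$ be compact and convex, and let $q_1,\dots,q_J\in\cO(L)$ have no common zero on $L$. Then there are polynomials $b_j$ with $|1-\sum b_jq_j|<\frac18$ on $L$.

(2) Let $U,U'\subset\C^m$ be open sets with $U\cup U'$ convex, and let $\gamma_\nu\to0$ in $\cO(U\cap U')$. Then $\gamma_\nu=\beta'_\nu-\beta_\nu$, where $\beta_\nu\to0$ in $\cO(U)$ and $\beta'_\nu\to0$ in $\cO(U')$. Here convergence means locally uniform convergence.
\end{lemma}
\begin{proof}
For (1), solve $\sum b_jq_j=1$ on a convex neighborhood of $L$ and approximate the $b_j$ by polynomials. For (2), the map $(\beta,\beta')\mapsto\beta'-\beta$ is onto, because the first Cousin problem is solvable on $U\cup U'$. A continuous linear surjection between Fr\'echet spaces is open, so null sequences lift to null sequences.
\end{proof}

The following lemma generalizes the passage from \eqref{eq-main} to \eqref{eq-moduli}.

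\begin{lemma}\label{lem-reduction}
Let $E$ be as in Theorem~B, and let $L$ be a compact subset of $\C^n\setminus E$. There are linear forms $\lambda_1,\dots,\lambda_J$, spanning a space of complex dimension at least $2$, and a compact convex set $Z\subset\C^J$, such that
\[
E\subset\zeta^{-1}(Z)\subset\C^n\setminus L,\qquad
\text{where}\quad\zeta=(\e^{\lambda_1},\dots,\e^{\lambda_J}).
\]
\end{lemma}
\begin{proof}
By compactness there are finitely many exponential sums $H_i$, with exponents in $B(E)$, such that every point of $L$ satisfies $|H_i|>\sup_E|H_i|$ for some $i$. Let $\lambda_1,\dots,\lambda_J$ consist of all these exponents and two independent elements of $B(E)$. Then $H_i=l_i\circ\zeta$ with $l_i$ linear on $\C^J$. Define $Z$ by the inequalities $|w_j|\le\sup_E|\e^{\lambda_j}|$ and $|l_i(w)|\le\sup_E|H_i|$.
\end{proof}

Applying this to $L=f(K)$, we see that Theorem~B only has to be proved for sets of the form $\zeta^{-1}(Z)$. By Remark~\ref{rem-product} we may also split off the common kernel of the forms $\lambda_j$ and then change coordinates linearly. This justifies the following.

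\medskip\noindent\textbf{Convention:}
In the rest of this section, in Section~4 and in the appendices,
\[
n\ge2,\qquad \lambda_j(z)=z_j\ \ (1\le j\le n),\qquad
E=\zeta^{-1}(Z)\ne\emptyset,\qquad \Omega=\C^n\setminus E,
\]
where $Z\subset\C^J$ is compact and convex.

\medskip
We write
\[
d(z)=\mathrm{dist}(z,E),\qquad E_r=\{d\le r\},\qquad
P_c=\{z:\re\lambda_j(z)\le c\ \text{for all}\ j\}.
\]
Fix $h\ge0$ with $E\subset P_h$. The sets $P_c$ are convex. Every $E_r$ and every compact set lies in one of them. Let $\Lambda$ be the set of linear combinations of the $\lambda_j$ with non-negative integer coefficients. The basic fact is:
\begin{equation}\label{eq-bounded}
\text{for }\mu\in\Lambda,\ \text{the function }\e^\mu\text{ and its derivatives are bounded on each }P_c.
\end{equation}

Finally we introduce a base point and the \emph{thickened cross}
\[
p=(h+2,\dots,h+2),\qquad
X=\{w\in\C^n:\ |w_1|\le1\ \text{or}\ |w_2|\le1\}.
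\]
Since $\re z_1\le h$ and $\re z_2\le h$ on $E$, we have
\begin{equation}\label{eq-cross}
d(p+w)\ge1\qquad\text{for all }w\in X.
\end{equation}

\begin{lemma}\label{lem-connected}
For every compact convex set $K\subset\C^m$, the space $\cO(K,\Omega)$ is path connected.
\end{lemma}
\begin{proof}
Fix $x_0\in K$. The maps $x\mapsto f(x_0+s(x-x_0))$, $0\le s\le1$, join any $f$ to a constant. So it suffices to show that $\Omega$ is connected.

The set $\C^n\setminus P_h\subset\Omega$ is the union of the half-spaces $\{\re\lambda_j>h\}$ with $\lambda_j\ne0$. Two such half-spaces meet if their forms are independent over $\C$. Each non-zero $\lambda_j$ is independent of $z_1$ or of $z_2$. Hence $\C^n\setminus P_h$ is connected.

Now take $a\in\Omega$, and let $D$ be the component containing $a$ of $\Omega\cap(a+\C e_1)$. We claim that $D\not\subset P_h$, which finishes the proof. Choose a linear form $l$ on $\C^J$ with $\re l(\zeta(a))>\max_Z\re l$. If $D\subset P_h$, then $D$ is a plane domain omitting a half-plane, and the harmonic function $\re l\circ\zeta$ is bounded on it. All finite boundary points of $D$ lie in $E$. By the Phragm\'en--Lindel\"of principle, $\re l\circ\zeta\le\max_Z\re l$ on $D$. This fails at $a$.
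\end{proof}

\section{Convex case and examples with Oka complement}

In this section we assume Theorem~B and prove Theorem~A. The empty set is trivial, so let $E\ne\C^n$ be non-empty, closed and convex. By the separation theorem,
\begin{equation}\label{eq-separation}
E=\bigcap_{\mu\in B(E)}\{\re\mu\le\sup{}_E\,\re\mu\}.
\end{equation}
Let $k$ be the dimension of the complex linear span of $B(E)$. Then $k\ge1$. By \eqref{eq-separation}, $k=1$ holds exactly when $E=\lambda^{-1}(E_0)$ for a non-zero form $\lambda$ and a closed convex set $E_0\subset\C$. There are three cases.

\vspace{3mm}\noindent
$\bullet$~~\textbf{Case 1: $k=1$ and $E_0$ has more than one point}.

For an entire map $F$ with values outside $E$, the function $\lambda\circ F$ omits two values. By Picard's theorem it is constant. So the inclusion of a small closed ball into $\C^n\setminus E$ cannot be approximated by such maps, and the complement is not Oka.

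\vspace{3mm}\noindent
$\bullet$~~\textbf{Case 2: $k=1$ and $E_0$ is a point}.

The complement is $\C^*\times\C^{n-1}$. It is covered by $\C^n$, hence is Oka.

\vspace{3mm}\noindent
$\bullet$~~\textbf{Case 3: $k\ge2$}.

By \eqref{eq-separation}, each $a\notin E$ satisfies $|\e^{\mu(a)}|>\sup_E|\e^\mu|$ for some $\mu\in B(E)$. So $E$ is exponentially convex, and its complement is Oka by Theorem~B.

\medskip
This proves Theorem~A. We record some special cases.

\begin{example}[Real affine subspaces]
The complement of a proper real affine subspace of $\C^n$ is Oka if and only if the subspace has real codimension at least $2$. Thus $\C^n\setminus\R^k$ is Oka for all $n\ge2$ and $0\le k\le n$.
\end{example}

\begin{example}[Tubes]
Let $Y\ne\R^n$ be a non-empty closed convex subset of $\R^n$. The complement of $\R^n+\ii Y$ is Oka unless $Y$ is a hyperplane, a half-space or a slab. For instance, the union of two half-spaces
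\[
\{\mathrm{Im}\,z_1>0\}\cup\{\mathrm{Im}\,z_2>0\}\subset\C^2
\]
is Oka, although neither half-space is.
\end{example}

\section{Exponentially convex sets and approximation}

We now prove Theorem~B, under the Convention of Section~2. First we carry the cross $p+X$ to any given holomorphic family of points of $\Omega$. Then we use its two arms to enlarge the domain of a holomorphic map.

\subsection{Automorphisms which almost fix $E$}

Let $K\subset\C^m$ be compact and convex. A \emph{family of automorphisms} consists of maps $A_x\in\mathrm{Aut}(\C^n)$, defined for $x$ in a neighborhood of $K$, such that $A_x(z)$ and $A_x^{-1}(z)$ are holomorphic in $(x,z)$. A vector field is called \emph{admissible} if it is a finite sum
\begin{equation}\label{eq-admissible}
V(x,z)=\sum_{\alpha=1}^N c_\alpha(x)\,\e^{\mu_\alpha(z)}v_\alpha,
\end{equation}
where $c_\alpha\in\cO(K)$, $\mu_\alpha\in\Lambda$, $v_\alpha\in\C^n$ and $\mu_\alpha(v_\alpha)=0$. Admissible fields form an $\cO(K)$-module. The flow of each summand consists of shears \eqref{eq-shear}.

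\begin{definition}\label{def-linked}
Two maps $f,g\in\cO(K,\Omega)$ are \emph{linked} if there are $r>0$ and a sequence of families of automorphisms $A^\nu$ with the following properties as $\nu\to\infty$, uniformly in $x\in K$.

1) $A^\nu_x(z)-z\to0$ and $(A^\nu_x)^{-1}(z)-z\to0$, uniformly for $z\in E_r$.

2) $A^\nu_x(f(x)+w)\to g(x)+w$ and $(A^\nu_x)^{-1}(g(x)+w)\to f(x)+w$, uniformly for $|w|\le r$.
\end{definition}

This is an equivalence relation. For symmetry we take inverses. For transitivity we compose the families and replace the smaller of the two radii by its half.

\begin{proposition}\label{prop-linked}
Any two maps in $\cO(K,\Omega)$ are linked.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem-connected} it is enough to show that the equivalence classes are open. Fix $f$, and take $r$ from Lemma~\ref{lem-field} in Appendix~A. Suppose that $a=g-f$ satisfies $|a|\le r/4$ on $K$. For $0<\epsilon<1/n$, take the fields $V_1,\dots,V_n$ of that lemma, and put
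\[
V(x,z)=\sum_{k=1}^n a_k(x)V_k(x,z),\qquad \eta=nr\epsilon/4<r/4.
\]
Then $V$ is admissible, and for $x\in K$ we have
\[
|V(x,z)|\le\eta\quad(z\in E_r),\qquad
|V(x,z)-a(x)|\le\eta\quad(|z-f(x)|\le r).
\]

Consider the integral curves of $V(x,\cdot)$. A curve starting in $E_{r/4}$ exists for $-1\le t\le1$ and moves by at most $\eta$. For $|w|\le r/4$, the curve starting at $f(x)+w$ exists for $0\le t\le1$ and stays within $\eta$ of $f(x)+w+ta(x)$. The same estimate holds for the curve which ends at $g(x)+w$ at time $1$. All these curves lie in one set $P_c$.

By Lemma~\ref{lem-product} in Appendix~B, there is a family of automorphisms which maps the initial points of these curves as close as we like to their end points, and whose inverse does the reverse. Letting $\epsilon\to0$, we obtain 1) and 2) with the radius $r/4$.
\end{proof}

\begin{corollary}\label{cor-cross}
For every $f\in\cO(K,\Omega)$ there are $0<r\le\frac12$ and families of automorphisms $A^\nu$ such that
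\begin{gather}
A^\nu_x(p+w)\to f(x)+w\quad\text{uniformly for }x\in K,\ |w|\le r,\label{eq-near}\\
d\big(A^\nu_x(p+w)\big)\ge r\quad\text{for all }\nu,\ x\in K,\ w\in X.\label{eq-far}
\end{gather}
\end{corollary}
\begin{proof}
Link the constant map $p$ to $f$, with $r\le\frac12$. This gives \eqref{eq-near}. For large $\nu$, condition 1) shows that $(A^\nu_x)^{-1}(E_r)\subset E_{3/4}$. By \eqref{eq-cross} this set does not meet $p+X$. So \eqref{eq-far} holds after we discard finitely many terms.
\end{proof}

\subsection{Approximation on a larger convex set}

\begin{proposition}\label{prop-step}
Let $Q\subset\C^m$ be compact and convex. Let $\ell$ be a real affine function such that $K_0=Q\cap\{\ell\le0\}$ is non-empty. Then every $f\in\cO(K_0,\Omega)$ is a uniform limit on $K_0$ of maps in $\cO(Q,\Omega)$.
\end{proposition}
\begin{proof}
Write $\ell=\re\xi$ with $\xi$ complex affine. Let $Q_t$ be the closed $t$-neighborhood of $Q$, and put $K_t=Q_t\cap\{\ell\le t\}$. Fix $\delta>0$ so small that $f\in\cO(K_\delta,\Omega)$.

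Call $g\in\cO(K_\delta,\Omega)$ \emph{extendable} if there are $0<t\le\delta$, $c>0$ and maps $F_\nu\in\cO(Q_t,\C^n)$ such that
\begin{equation}\label{eq-extendable}
d\circ F_\nu\ge c\ \text{ on }Q_t,\qquad F_\nu\to g\ \text{ uniformly on }K_t.
\end{equation}
Constant maps are extendable, and we must show that $f$ is. By Lemma~\ref{lem-connected} it suffices to prove this claim: every $g_0\in\cO(K_\delta,\Omega)$ has a neighborhood in which either all maps are extendable or none is.

Take $r$ and $A^\nu$ from Corollary~\ref{cor-cross}, applied to $g_0$ on $K_\delta$. Consider
\[
g=g_0+a,\qquad g'=g_0+a',\qquad |a|,|a'|<r/2\ \text{ on }K_\delta.
\]
Suppose that $g$ satisfies \eqref{eq-extendable}, and put $\tau=t/5$. We show in two steps that $g'$ is extendable.

\medskip
\textbf{Step 1: passing from $g'$ to $g$ inside the cross.}
The set $\xi(Q_\delta)\subset\C$ is compact and convex. By Runge's theorem there are polynomials $\chi_\nu,\tilde\chi_\nu$ in one variable such that, uniformly on $Q_\delta$,
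\[
\chi_\nu\circ\xi\to\begin{cases}1,&\ell\le\tau,\\0,&\ell\ge2\tau,\end{cases}
\qquad
\tilde\chi_\nu\circ\xi\to\begin{cases}1,&\ell\le3\tau,\\0,&\ell\ge4\tau.\end{cases}
\]
Define $w^\nu\in\cO(K_\delta,\C^n)$ by
\[
w^\nu_1=a_1+(\chi_\nu\circ\xi)(a'_1-a_1),\qquad
w^\nu_j=a_j+(\tilde\chi_\nu\circ\xi)(a'_j-a_j)\quad(j\ge2).
\]
The first coordinate is uncontrolled only in the slab $\tau<\ell<2\tau$. The others are uncontrolled only in the slab $3\tau<\ell<4\tau$. Since these slabs are disjoint, for large $\nu$ we have $|w_2^\nu|\le1$ where $\ell\le3\tau$, and $|w^\nu_1|\le1$ where $\ell\ge2\tau$. Hence $w^\nu(K_\delta)\subset X$.

Now put
\[
G_\nu(x)=A^\nu_x\big(p+w^\nu(x)\big).
\]
By \eqref{eq-far}, $d\circ G_\nu\ge r$ on $K_\delta$. By \eqref{eq-near}, we have uniform convergence
\[
G_\nu\to g'\ \text{ on }K_\delta\cap\{\ell\le\tau\},\qquad
G_\nu\to g\ \text{ on }K_\delta\cap\{\ell\ge4\tau\}.
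\]

\medskip
\textbf{Step 2: gluing.}
Let $W$ be the interior of $Q_t$, and put
\[
U=W\cap\{\ell<5\tau\},\qquad U'=W\cap\{\ell>4\tau\}.
\]
Then $U\subset K_t$ and $U\cup U'=W$. On $U\cap U'$ both $G_\nu$ and $F_\nu$ converge uniformly to $g$. Apply Lemma~\ref{lem-cartan}(2) to each component of $G_\nu-F_\nu$. We obtain $\beta_\nu\to0$ on $U$ and $\beta'_\nu\to0$ on $U'$ such that
\[
F'_\nu=\begin{cases}G_\nu+\beta_\nu&\text{on }U,\\ F_\nu+\beta'_\nu&\text{on }U'\end{cases}
\]
is a well-defined holomorphic map on $W$.

The set $Q_\tau$ is the union of the compact sets $Q_\tau\cap\{\ell\le\frac92\tau\}\subset U$ and $Q_\tau\cap\{\ell\ge\frac92\tau\}\subset U'$. Therefore, for large $\nu$,
\[
d\circ F'_\nu\ge\tfrac12\min(c,r)\ \text{ on }Q_\tau.
\]
Moreover $F'_\nu\to g'$ uniformly on $K_\tau$. Thus $g'$ is extendable, and the claim is proved.
\end{proof}

\begin{remark}
The lower bounds in \eqref{eq-far} and \eqref{eq-extendable} do not depend on $\nu$. This is why a simple additive correction suffices in Step~2, however large the maps $G_\nu$ and $F_\nu$ become.
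\end{remark}

\begin{proof}[Proof of Theorem B]
Let $K\subset\C^m$ be compact and convex, and let $f\in\cO(K,\Omega)$. After enlarging $K$ slightly we may assume that it is a convex polytope. Let $Q$ be any closed cube containing it. Then
\[
K=Q\cap\{\ell_1\le0\}\cap\dots\cap\{\ell_N\le0\}
\]
for some real affine functions $\ell_i$. Removing these inequalities one at a time by Proposition~\ref{prop-step}, we approximate $f$ on $K$ by maps in $\cO(Q,\Omega)$.

Take closed cubes $K\subset Q^1\subset Q^2\subset\cdots$ whose interiors exhaust $\C^m$, and let $0<\epsilon<1$. By what we have just shown, we can choose $F_i\in\cO(Q^i,\Omega)$ inductively so that $|F_1-f|<\epsilon$ on $K$ and
\[
\max_{Q^i}|F_{i+1}-F_i|\le2^{-i-1}\min\Big\{\epsilon,\ \min_{Q^1}d\circ F_1,\ \dots,\ \min_{Q^i}d\circ F_i\Big\}.
\]
The limit $F$ is entire, and $|F-f|<2\epsilon$ on $K$. On $Q^i$ it satisfies $d\circ F\ge\frac12\min_{Q^i}d\circ F_i>0$. So $F$ maps $\C^m$ into $\Omega$, and $\Omega$ is Oka. Together with the reduction in Section~2, this proves Theorem~B.
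\end{proof}

\section{Non-convex examples and the equation $\phi=\bar\psi$}

\begin{theorem}\label{thm-torus}
Let $Y=(\C^*)^k\times\C^l$ with $k+l\ge2$, and let $L\subset Y$ be a compact $\cO(Y)$-convex set. Then $Y\setminus L$ is Oka.
\end{theorem}
\begin{proof}
We may assume $L\ne\emptyset$. Let $E$ be the preimage of $L$ under the covering
\[
\C^k\times\C^l\to Y,\qquad (z,w)\mapsto(\e^{z_1},\dots,\e^{z_k},w).
\]
Consider the forms $\alpha\cdot z+\mu(w)$, where $\alpha\in\mathbb{Z}^k$ and $\mu$ is any linear form on $\C^l$. They belong to $B(E)$ and span the dual of $\C^{k+l}$. Their exponentials descend to $Y$. They span a dense subspace of $\cO(Y)$, by Laurent expansion and because $w_j=\lim_{s\to0}(\e^{sw_j}-1)/s$. Hence $E$ is exponentially convex. Now apply Theorem~B and Remark~\ref{rem-product}.
\end{proof}

For $l\ge1$ the manifold $Y$ has the density property \cite{Va}, and we recover a case of Kusakabe's theorem. The case $l=0$ is not covered by that argument.

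\begin{example}[Periodic subsets of $\R^n$]
Every compact subset $L$ of the torus $T=\{|w_1|=\dots=|w_n|=1\}$ is holomorphically convex in $(\C^*)^n$. Indeed, the functions $w_j^{\pm1}$ separate it from the points outside $T$, and $\prod(1+w_j/a_j)$ separates it from $a\in T\setminus L$. So for $n\ge2$ the complement in $\C^n$ of any closed $\mathbb{Z}^n$-periodic subset of $\R^n$ is Oka.
\end{example}

We return to \eqref{eq-main}. Liu, Ma, Wang and Wang asked for general results about this equation \cite[Problem~6]{LMWW}. Within fixed algebraic families, solutions may be unavoidable, as the main lemma of \cite{MW} shows. When both functions may vary among all holomorphic functions, the only obstruction is topological.

\begin{corollary}\label{cor-runge}
Let $S$ be a Stein manifold, $K\subset S$ a compact $\cO(S)$-convex set, and $c\ge0$. Let $\phi,\psi$ be holomorphic near $K$. Suppose that $\phi-\bar\psi$ agrees near $K$ with a continuous function $u$ on $S$ satisfying $|u|>c$. Then $\phi,\psi$ can be approximated uniformly on $K$ by functions $\phi_1,\psi_1\in\cO(S)$ with
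\[
|\phi_1-\bar\psi_1|>c\quad\text{on }S.
\]
\end{corollary}
\begin{proof}
The set $\{(\phi,\psi)\in\C^2:|\phi-\bar\psi|\le c\}$ is closed and convex, and it contains no complex line. By Theorem~A its complement is Oka. Choose a continuous function $\psi_0$ on $S$ which equals $\psi$ near $K$. Then apply Theorem~\ref{thm-oka} to the map $(u+\bar\psi_0,\psi_0)$.
\end{proof}

\begin{example}[Complete stationary planes]
Let $\phi,\psi$ be holomorphic near a closed disk $K\subset\C$, with $\phi\ne\bar\psi$ everywhere. By the representation formula in \cite{MW},
\[
{\bf x}=2\,\mathrm{Re}\int\Big(\phi+\psi,\ -\ii(\phi-\psi),\ 1-\phi\psi,\ 1+\phi\psi\Big)\mathrm{d}z
\]
is a stationary surface in $\R^4_1$ with metric $4|\phi-\bar\psi|^2|\mathrm{d}z|^2$. Apply Corollary~\ref{cor-runge} with $S=\C$ and $0<c<\min_K|\phi-\bar\psi|$. The resulting metrics are at least $4c^2|\mathrm{d}z|^2$. Hence ${\bf x}$ is a uniform limit on $K$ of complete stationary immersions of $\C$ whose Gauss maps both omit $\infty$.
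\end{example}

The union of two parallel translates $\R^2$ and $\R^2+\ii a$, $a\in\R^2\setminus\{0\}$, is not exponentially convex, by the three lines theorem. Our method therefore leaves open the following question.

\begin{problem}
Is the domain $\{(\phi,\psi)\in\C^2:\ \phi-\bar\psi\ne0,1\}$ an Oka manifold?
\end{problem}

\section{Appendix A}

The lemma below supplies the vector fields used in Proposition~\ref{prop-linked}. It is essential that $r$ is chosen before $\epsilon$.

\begin{lemma}\label{lem-field}
Let $K\subset\C^m$ be compact and convex, and let $f\in\cO(K,\Omega)$. There is $r>0$ with the following property. For every $\epsilon>0$ there are admissible fields $V_1,\dots,V_n$ such that, for all $x\in K$,
\[
|V_k(x,z)|\le\epsilon\quad(z\in E_r),\qquad
|V_k(x,z)-e_k|\le\epsilon\quad(|z-f(x)|\le r).
\]
\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be the algebra of finite sums $\sum c_\alpha(x)\e^{\mu_\alpha(z)}$ with $c_\alpha\in\cO(K)$ and $\mu_\alpha\in\Lambda$.

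First we separate $K\times E$ from the graph of $f$ by an element of $\mathcal{A}$. Put $g=\zeta\circ f$. Since $g(x)\notin Z$, the functions $w_j-g_j(x)$ have no common zero on the compact convex set $K\times Z$. Take polynomials $b_j(x,w)$ as in Lemma~\ref{lem-cartan}(1), and define
\[
u(x,z)=1-\sum_{j=1}^J b_j(x,\zeta(z))\big(\e^{\lambda_j(z)}-g_j(x)\big).
\]
Then $u\in\mathcal{A}$, $|u|<\frac18$ on $K\times E$, and $u(x,f(x))=1$. By \eqref{eq-bounded}, $u$ is Lipschitz in $z$ on each $P_c$, uniformly for $x\in K$. So there is $0<r\le\frac18$ such that
\begin{align*}
|u|&\le\tfrac14\quad\text{on }D_0=K\times E_{2r},\\
|u-1|&\le\tfrac14\quad\text{on }D_1=\{(x,z):x\in K,\ |z-f(x)|\le2r\}.
\end{align*}

Now fix $k$ and $\eta>0$. Since $n\ge2$, we can choose an index $l\ne k$ with $l\le n$. The function $y=\e^{z_l-f_l(x)}-1$ belongs to $\mathcal{A}$. On $D_1$ we have $|y|<\frac12$ and $\log(1+y)=z_l-f_l(x)$. Hence a Taylor polynomial $T$ of $\log(1+y)$ satisfies
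\[
|T(y)-(z_l-f_l(x))|\le\eta\quad\text{on }D_1.
\]
By \eqref{eq-bounded}, $|T(y)|\le C$ on $D_0\cup D_1$ for some $C\ge1$. Runge's theorem gives a polynomial $R$ with
\[
|R(s)|\le\eta/C\quad(|s|\le\tfrac14),\qquad
|R(s)-1|\le\eta/C\quad(|s-1|\le\tfrac14).
\]
Then $H=T(y)R(u)$ lies in $\mathcal{A}$, and
\begin{equation}\label{eq-H}
|H|\le\eta\ \text{ on }D_0,\qquad |H-(z_l-f_l(x))|\le2\eta\ \text{ on }D_1.
\end{equation}

Write $H=\sum c_\alpha(x)\e^{\mu_\alpha(z)}$, and set
\[
V_k=\frac{\partial H}{\partial z_l}\,e_k-\frac{\partial H}{\partial z_k}\,e_l
=\sum_\alpha c_\alpha(x)\,\e^{\mu_\alpha(z)}\big(\mu_\alpha(e_l)e_k-\mu_\alpha(e_k)e_l\big).
\]
The vector in the last bracket is annihilated by $\mu_\alpha$, so $V_k$ is admissible. Apply Cauchy's estimates on polydisks of radius $r$ to \eqref{eq-H}. This gives the two required inequalities with $2\eta/r$ in place of $\epsilon$. It remains to take $\eta=r\epsilon/2$.
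\end{proof}

\section{Appendix B}

The next lemma is the product formula of Anders\'en--Lempert theory \cite{An,AL,FR}. It is usually stated on compact sets, whereas we need it uniformly on the unbounded sets $P_c$.

\begin{lemma}\label{lem-product}
Let $V$ be an admissible field and let $c\in\R$. There are families of automorphisms $A^\nu$ and constants $C,\nu_0$ with the following property. If $\nu\ge\nu_0$, $x\in K$, and $\gamma:[0,1]\to P_c$ is an integral curve of $V(x,\cdot)$, then
\[
|A^\nu_x(\gamma(0))-\gamma(1)|\le\frac C\nu,\qquad
|(A^\nu_x)^{-1}(\gamma(1))-\gamma(0)|\le\frac C\nu.
\]
\end{lemma}
\begin{proof}
Write $V$ as in \eqref{eq-admissible}, and put
\[
S^t_{\alpha,x}(z)=z+t\,c_\alpha(x)\,\e^{\mu_\alpha(z)}v_\alpha.
\]
Since $\mu_\alpha(v_\alpha)=0$, this is an automorphism with inverse $S^{-t}_{\alpha,x}$. Define
\[
T_x=S^{1/\nu}_{N,x}\circ\dots\circ S^{1/\nu}_{1,x},
\]
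and let $A^\nu_x$ be the $\nu$-th iterate of $T_x$.

Choose $\sigma>0$ so that the closed $2\sigma$-neighborhood of $P_c$ lies in $P_{c+1}$. By \eqref{eq-bounded} there is a constant $M$ which bounds each summand of $V$, and also its Lipschitz constant, on the convex set $P_{c+1}$ for all $x\in K$.

Suppose $\nu\ge NM/\sigma$ and $\mathrm{dist}(z,P_c)\le\sigma$. Then all the intermediate points in the composition $T_x(z)$ lie within $NM/\nu$ of $z$, and hence in $P_{c+1}$. Therefore
\[
\big|T_x(z)-z-\nu^{-1}V(x,z)\big|\le N^2M^2\nu^{-2}.
\]
For the points $\gamma_i=\gamma(i/\nu)$ we have in the same way
\[
\big|\gamma_{i+1}-\gamma_i-\nu^{-1}V(x,\gamma_i)\big|\le N^2M^2\nu^{-2}.
\]

Let $\delta_i$ be the distance from $\gamma_i$ to the $i$-th iterate of $\gamma_0$ under $T_x$. Then $\delta_0=0$, and as long as $\delta_i\le\sigma$ we have
\[
\delta_{i+1}\le(1+NM/\nu)\,\delta_i+2N^2M^2\nu^{-2}.
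\]
Put $C=2N^2M^2\e^{NM}$, and assume also $\nu\ge C/\sigma$. By induction, $\delta_i\le C/\nu\le\sigma$ for all $i\le\nu$. The case $i=\nu$ is the first inequality.

The inverse $T_x^{-1}$ is a composition of the same kind for the field $-V$, with the factors in reverse order. Applying the same argument to the curve $\gamma(1-t)$ gives the second inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} E. Anders\'en, \emph{Volume-preserving automorphisms of $\C^n$}, Complex Variables Theory Appl. 14 (1990), 223--235.

\bibitem{AL} E. Anders\'en, L. Lempert, \emph{On the group of holomorphic automorphisms of $\C^n$}, Invent. Math. 110 (1992), 371--388.

\bibitem{Fo1} F. Forstneri\v{c}, \emph{Runge approximation on convex sets implies the Oka property}, Ann. of Math. 163 (2006), 689--707.

\bibitem{Fo2} F. Forstneri\v{c}, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.

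\bibitem{Fo3} F. Forstneri\v{c}, \emph{Recent developments on Oka manifolds}, Indag. Math. 34 (2023), 367--417.

\bibitem{FR} F. Forstneri\v{c}, J.-P. Rosay, \emph{Approximation of biholomorphic mappings by automorphisms of $\C^n$}, Invent. Math. 112 (1993), 323--349.

\bibitem{FW} F. Forstneri\v{c}, E. F. Wold, \emph{Oka domains in Euclidean spaces}, Int. Math. Res. Not. (2024), 1801--1824.

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{Ku1} Y. Kusakabe, \emph{Elliptic characterization and localization of Oka manifolds}, Indiana Univ. Math. J. 70 (2021), 1039--1054.

\bibitem{Ku2} Y. Kusakabe, \emph{Oka properties of complements of holomorphically convex sets}, Ann. of Math. 199 (2024), 899--917.

\bibitem{LMWW} Z. Liu, X. Ma, C. Wang, P. Wang, \emph{Global geometry and topology of spacelike stationary surfaces in the 4-dimensional Lorentz space}, arXiv:1103.4700.

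\bibitem{MW} X. Ma, P. Wang, \emph{Complete stationary surfaces in $\R^4_1$ with total curvature $-\int K\mathrm{d}M=4\pi$}, arXiv:1210.8254.

\bibitem{Va} D. Varolin, \emph{The density property for complex manifolds and geometric structures}, J. Geom. Anal. 11 (2001), 135--160.

\end{thebibliography}

\end{document}
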